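\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Novikov--Shubin invariants of three-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spectrum near zero of the Laplacian on one-forms on the universal cover of a compact three-manifold. Its accumulation at zero is measured by the second Novikov--Shubin invariant. We determine this invariant for every compact three-manifold, with arbitrary boundary. It equals $1$, $2$ or $3$ unless there is a spectral gap. This proves the rationality conjecture of Lott and L\"uck in dimension three. For closed non-geometric graph manifolds we find the exact order of the spectral density function, which carries a logarithmic correction.
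\end{abstract}

\noindent{\small Keywords: Novikov--Shubin invariant, spectral density, JSJ decomposition.\\
MSC2020: 58J50, 57K30, 46L10.}

\section{Introduction}

On a closed Riemannian manifold the heat flow on forms converges exponentially fast. On the universal cover it need not, because the spectrum of the Laplacian may accumulate at zero. Novikov and Shubin \cite{NS} measured this accumulation by an exponent, which is a homotopy invariant \cite{GS} and can be read off from a triangulation \cite{Ef}. Let $M$ be a compact connected triangulated manifold with fundamental group $G$, and let $C^p(M)$ be the space of square summable $p$-cochains on its universal cover $\wt M$. With $d:C^1(M)\to C^2(M)$ the coboundary and $\tr$ the von Neumann trace of $G$, the \emph{spectral density function} and the \emph{second Novikov--Shubin invariant} are
\begin{equation}\label{def F}
F_M(\la):=\tr \mathbf 1_{(0,\la]}(|d|)\,,\qquad
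\alpha_2(M):=\liminf_{\la\downarrow0}\frac{\log F_M(\la)}{\log\la}\,.
\end{equation}
If $F_M$ vanishes near zero one sets $\alpha_2(M):=\infty^+$, a symbol larger than $\infty$. The invariant $\alpha_p$ is defined in the same way from $d:C^{p-1}\to C^p$.

The first invariant is determined by the growth and amenability of $G$ (see \cite[Theorem~2.55]{Lu}). In higher degrees exact values are known mainly when $\wt M$ is homogeneous and harmonic analysis applies, as for the Heisenberg group \cite{Lo} and for symmetric spaces \cite{Lo,Ol}. Lott and L\"uck \cite{LL} conjectured that the invariants of every compact manifold are positive, and rational when finite. This holds for virtually abelian \cite{Lo} and virtually free \cite{Sa} fundamental groups. The corresponding statement for arbitrary group ring elements is false \cite{Gr}.

The conjecture arose from the study of three-manifolds, where $\alpha_2$ is the only invariant in question. Lott and L\"uck computed it for closed hyperbolic manifolds and for Seifert manifolds. Assuming geometrization, now a theorem, they proved $\alpha_2>0$ in general. They also showed $\alpha_2\ge1$ for Sol manifolds, and $\alpha_2\le2$ when the boundary contains an incompressible torus; see \cite[Theorem~4.2]{Lu}, and \cite{Kam} for related upper bounds for non-uniform lattices. Their gluing argument uses an inequality in which the reciprocals of the invariants add up along exact sequences, so gluing along tori loses part of the exponent. To our knowledge neither the value nor the rationality of $\alpha_2$ has been known for closed irreducible manifolds that are not geometric, or for hyperbolic knot exteriors.

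In Theorem~\ref{thm:main} we show that no such loss occurs, and we compute $\alpha_2$ in all remaining cases. The upper bound on $F_M$ comes from solving $da=\om$ on each piece of the torus decomposition with prescribed values on the boundary tori. These values are the same from both sides of a torus, so the solutions fit together. On a hyperbolic piece the solution is a truncated angular form around a geodesic, and adjusting it along all horospheres costs only logarithmic factors. Some such factor is necessary: Theorem~\ref{thm:graph} shows that $F_M(\la)$ has order $\la\log(1/\la)$ for closed non-geometric graph manifolds.

Several ingredients have precedents. Contracting a complex by means of a central element is a standard device in $L^2$-theory, and the fibre plays this role for Seifert manifolds in \cite{LL}. Bounding a spectral measure through the growth of truncated solutions is familiar from subordinacy theory \cite{JL}. The spectral gap in Theorem~\ref{thm:main}(iii) is an instance of the vanishing of $L^p$-cohomology in negative curvature studied by Pansu \cite{Pa} and Bourdon \cite{Bo}. We include a short proof of it and do not claim it as new.

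\section{Main results}

We call a compact connected three-manifold \emph{reduced} if it is orientable and irreducible, its boundary is empty or incompressible, and its fundamental group is infinite. Reduced manifolds are aspherical. Given any compact connected three-manifold, we pass to an orientable cover of degree at most two, cap off boundary spheres, take prime summands and cut along compressing discs. The reduced manifolds among the resulting components are its \emph{factors}.

\begin{lemma}[Reduction to factors]\label{lem:reduction}
The invariant $\alpha_2(M)$ is the minimum of $\alpha_2$ over the factors of $M$. It equals $\infty^+$ if there are none.
\end{lemma}

This lemma is standard, and we recall its proof in Appendix~\ref{app:top}. We take the following results from \cite[Theorem~0.1]{LL}; see also \cite[Theorems~4.1 and~4.2]{Lu}.

\begin{proposition}[Lott--L\"uck]\label{prop:LL}
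Let $M$ be reduced. Its $L^2$-Betti numbers satisfy $b_1^{(2)}=-\chi(M)$ and $b_2^{(2)}=0$. If $M$ is closed and modelled on $\HH^3$, $\HH^2\times\R$ or $\wt{\mathrm{SL}}_2$, then $\alpha_2(M)=1$. For $\mathrm{Nil}$ the value is $2$, and for $\R^3$ it is $3$.
\end{proposition}

This covers the closed hyperbolic and closed Seifert manifolds. Any other reduced manifold is cut by its JSJ tori, of which there may be none, into \emph{pieces} with non-empty boundary. By geometrization (see \cite{AFW,Kap}) each piece has one of the following three types.

\begin{definition}[Types of pieces]
A piece is \emph{critical} if it is Seifert fibred over a hyperbolic orbifold, or if its interior is hyperbolic of finite volume. It is \emph{flat} if it is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. It has \emph{infinite volume} if it is atoroidal and has a boundary component of genus at least two.
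\end{definition}

Throughout the paper $\la>0$ is sufficiently small and
\[
L:=\log(1/\la)\,.
\]
We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $\la$, and $f\sim g$ if $f\lesssim g\lesssim f$.

\begin{theorem}[Classification of spectral densities]\label{thm:main}
Let $M$ be reduced, and neither a closed hyperbolic nor a closed Seifert manifold. Then exactly one of the following cases occurs.
\begin{enumerate}
\item[(i)] $M$ has a critical piece or is a closed Sol manifold. Then
\[
\la L^{-4}\lesssim F_M(\la)\lesssim\la L^2\,,\qquad \alpha_2(M)=1\,.
\]
\item[(ii)] $M$ has non-empty boundary and no critical piece, and $\pi_1M$ contains $\Z^2$. Then
\[
\la^2\lesssim F_M(\la)\lesssim\la^2L^2\,,\qquad \alpha_2(M)=2\,.
\]
\item[(iii)] $M$ has non-empty boundary and $\pi_1M$ does not contain $\Z^2$. Then $\alpha_2(M)=\infty^+$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Rationality in dimension three]\label{cor:main}
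Every compact connected three-manifold satisfies $\alpha_2\in\{1,2,3,\infty^+\}$, and each of its Novikov--Shubin invariants is a positive integer, $\infty$ or $\infty^+$. Moreover, $\alpha_2=1$ for every non-trivial knot exterior in $S^3$, and for every closed aspherical three-manifold whose fundamental group is not virtually nilpotent.
\end{corollary}

We do not claim that the powers of $L$ in Theorem~\ref{thm:main} are optimal. For graph manifolds we find the correct power.

\begin{theorem}[Logarithmic correction]\label{thm:graph}
Let $M$ be a closed reduced manifold that is not geometric and all of whose pieces are Seifert fibred. Then $F_M(\la)\sim\la L$.
\end{theorem}

\begin{remark}
For closed $M$ the simplicial and Riemannian spectral density functions agree near zero up to a dilation of $\la$ \cite{Ef}, \cite[Theorem~2.68]{Lu}. In the situation of Theorem~\ref{thm:graph}, the von Neumann trace of the heat operator on one-forms therefore has order $t^{-1/2}\log t$ as $t\to\infty$, for every Riemannian metric.
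\end{remark}

The paper is organized as follows. Section~\ref{sec:gluing} reduces upper bounds on $F_M$ to a boundary value problem on each piece, and Section~\ref{sec:pieces} solves that problem. Section~\ref{sec:lower} proves lower bounds in the presence of a critical piece or a torus. Section~\ref{sec:forms} treats Sol and graph manifolds, and ends with the proofs of the three results above. The appendices contain an example and two topological facts.

\subsection*{Notation}

Cochains are complex valued. The elementary cochains $\delta_\sigma$ form an orthonormal basis, which identifies chains with cochains and the boundary operator with $d^*$. The orthogonal projection of $C^2$ onto the cocycles is $Q$. A pointwise bound on a cochain refers to its value on a simplex and to any point of that simplex. If $\chi$ is a function on the vertices, then $\chi a$ is obtained by multiplying the value of $a$ on each simplex by the mean of $\chi$ over its vertices. If $\chi$ changes by $O(\la)$ along edges, then
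\begin{equation}\label{leibniz}
\norm{d(\chi a)-\chi\,da}\lesssim\la\,\norm{a}_{\chi}\,,
\end{equation}
where $\norm{\cdot}_\chi$ is the $\ell^2$-norm over the faces of simplices that meet the support of $\chi$.

We fix smooth functions $\chi_0,\kappa:\R\to[0,1]$ such that $\chi_0=1$ on $(-\infty,1]$ and $\chi_0=0$ on $[2,\infty)$, while $\kappa=0$ on $(-\infty,\frac12]$ and $\kappa=1$ on $[1,\infty)$. Near zero, a homotopy equivalence changes $F_M$ at most by a dilation of $\la$, and a finite cover multiplies it by the degree \cite[Chapter~2]{Lu}. Our estimates are insensitive to both.

\section{Gluing of primitives}\label{sec:gluing}

Let $M$ be as in Theorem~\ref{thm:main}, and let $\mathcal T$ consist of its JSJ tori and its boundary tori. A component of the preimage in $\wt M$ of a torus in $\mathcal T$ is called a \emph{plane}. We realize the boundary tori of the hyperbolic pieces as horospherical tori. Every diffeomorphism between flat tori is isotopic to an affine map. We may therefore give each $T\in\mathcal T$ a flat metric whose affine structure agrees with the horospherical one on each hyperbolic side of $T$. Then we triangulate $M$ smoothly, with $\mathcal T$ as a subcomplex.

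All operators between cochain spaces are equivariant, closed and densely defined. Such operators are affiliated with a finite von Neumann algebra, so they can be added and multiplied \cite[Chapter~8]{Lu}. In particular, any equivariant choice of square summable vectors $B\delta_\sigma$ defines an operator $B$. It satisfies $\norm B_2^2:=\tr B^*B=\sum\norm{B\delta_\sigma}^2$, with one $\sigma$ from each orbit. We measure operators by
\[
\nu(B):=\tr\min(B^*B,1)\,.
\]
This quantity is at most $\norm B_2^2$, and at most the von Neumann dimension of the closure of the range of $B$. It is preserved by induction to a larger group. Furthermore,
\begin{equation}\label{nu rules}
\nu(B+B')\le4\nu(B)+4\nu(B')\,,\qquad
\nu(UBU')\le\max\big(1,\norm U^2\norm{U'}^2\big)\,\nu(B)\,.
\end{equation}
Indeed, $\nu(B)=\int_0^\infty\min(\mu_t(B)^2,1)\,dt$ in terms of generalized singular values, and these satisfy $\mu_{2t}(B+B')\le\mu_t(B)+\mu_t(B')$ and $\mu_t(UBU')\le\norm U\norm{U'}\mu_t(B)$ by \cite[Lemma~2.5]{FK}.

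\begin{lemma}[Parametrix bound]\label{lem:parametrix}
Every operator $B:C^2(M)\to C^1(M)$ satisfies
\[
F_M(\la)\le4\nu(\la B)+4\nu\big((dB-1)Q\big)\,.
\]
If $B$ is bounded and $dBQ=Q$, then $F_M$ vanishes near zero.
\end{lemma}

\begin{proof}
The projection $P:=\mathbf 1_{(0,\la]}(|d^*|)$ on $C^2(M)$ satisfies $\nu(P)=F_M(\la)$, $QP=P$ and $\norm{Pd}\le\la$. The first claim follows from \eqref{nu rules} and the identity $P=(Pd)BP-P(dB-1)QP$. Under the second hypothesis the same identity gives $\norm P\le\la\norm B$, so $P=0$ for small $\la$.
\end{proof}

Next we choose primitives on the planes. We orient each torus in $\mathcal T$. On a plane with Euclidean coordinate $x$, let
\[
\vartheta(x):=\frac{x_1\,dx_2-x_2\,dx_1}{2\pi|x|^2}
\]
be the angular form. We choose equivariantly an interior point $x_\sigma$ of each positively oriented triangle $\sigma$ of each plane. For the edges $e$ of that plane we set
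\[
(b_\la\delta_\sigma)(e):=\int_e\chi_0(\la|x-x_\sigma|)\,\vartheta(x-x_\sigma)\,.
\]
We also allow $\la=0$ here, but apply $b_0$ only to finitely supported cochains. Stokes' theorem gives $db_0\delta_\sigma=\delta_\sigma$. It also shows that $db_\la\delta_\sigma-\delta_\sigma$ has size $O(\la^2)$ and is supported on $O(\la^{-2})$ triangles. Therefore
\begin{equation}\label{b bounds}
\norm{b_\la}_2^2\lesssim L\,,\qquad \norm{1-db_\la}_2^2\lesssim\la^2\,.
\end{equation}
The coefficients of $\chi_0(\la|x|)\vartheta$ have derivatives of size $O(|x|^{-2})$, uniformly in $\la\ge0$. Hence a fixed, finitely supported $2$-cochain $\om$ on a plane, with total sum $q$, satisfies
\begin{equation}\label{b far}
(b_\la\om)(e)=q\int_e\chi_0(\la|x|)\,\vartheta+O(|x|^{-2})\qquad\text{for large }|x|\,,
\end{equation}
again uniformly in $\la\ge0$.

For a piece $N$, let $r$ be the restriction of cochains from $\wt N$ to the union of its boundary planes.

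\begin{definition}[Cost]\label{def:cost}
A piece $N$ \emph{has primitives of cost} $m(\la)$ if for each small $\la$ there is an operator $B:C^2(N)\to C^1(N)$ such that
\[
\nu(\la B)+\nu\big((dB-1)Q\big)+\nu\big((rB-b_\la r)Q\big)\lesssim m(\la)\,.
\]
\end{definition}

\begin{proposition}[Gluing]\label{prop:gluing}
If all pieces of $M$ have primitives of cost $m(\la)$, then $F_M(\la)\lesssim m(\la)$.
\end{proposition}

\begin{proof}
The cover $\wt M$ is a union of copies $X$ of the universal covers of the pieces, glued along planes. Let $\wh C^p$ be the Hilbert sum of their cochain spaces, and let $R:C^2(M)\to\wh C^2$ be the restriction. It maps cocycles to cocycles. We induce the operators $B$, $(dB-1)Q$ and $(rB-b_\la r)Q$ of each piece to $G$ and take direct sums. This gives operators $\wh B$, $\wh K$ and $\wh K'$ on $\wh C^2$.

Choose a side of each JSJ torus. Let $J:\wh C^1\to C^1(M)$ assemble a family $a=(a_X)$ into one cochain, using the chosen side on each interior plane. The restriction of $Ja$ to $X$ differs from $a_X$ only by jumps of $a$ across planes of $X$. Suppose that $a=\wh BR\om$ for a cocycle $\om$. Since $b_\la r\om$ is the same from both sides of a plane, each jump is a difference of two components of $\wh K'R\om$. Thus $B:=J\wh BR$ satisfies
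\[
(dB-1)Q=U\wh KRQ+U'\wh K'RQ\,,
\]
with bounded operators $U,U'$ that do not depend on $\la$. Now apply \eqref{nu rules} and Lemma~\ref{lem:parametrix}.
\end{proof}

\section{Primitives on the pieces}\label{sec:pieces}

We begin with Seifert pieces, flat ones included. Their primitives are obtained by inverting a function of the fibre.

\begin{proposition}[Seifert pieces]\label{prop:seifert}
A Seifert fibred piece $N$ has primitives of cost $\la L$.
\end{proposition}

\begin{proof}
The regular fibre $c$ generates an infinite cyclic normal subgroup of $\pi_1N$, so its centralizer $G'$ has index at most two. It suffices to construct a $G'$-equivariant $B$. Indeed, $d$, $Q$, $r$ and $b_\la$ commute with $\pi_1N$, so by \eqref{nu rules} we may afterwards average $B$ over the cosets of $G'$.

The chain complex of $\wt N$ is a finite free resolution of $\Z$ over $\Z G'$, and $c$ acts on it as a chain map covering the identity. Hence $c-1=dh+hd$ on cochains, with a bounded equivariant $h$. The spectral measure of $c$ is Lebesgue measure on the circle. Therefore $B_0:=(c-1)^{-1}h$ is defined, and
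\[
dB_0Q=Q\,,\qquad \nu(\la B_0)\lesssim\int_{-\pi}^\pi\min\big(1,\la^2|e^{it}-1|^{-2}\big)\,dt\lesssim\la\,.
\]

The stabilizer of a boundary plane is a subgroup $\Z^2\subset G'$ that contains $c$. Under the Fourier transform, equivariant operators on that plane become matrix functions of $\xi\in[-\pi,\pi]^2$, and $c$ becomes $e^{in\cdot\xi}$ with $0\ne n\in\Z^2$. The preceding argument, applied to the two generators of $\Z^2$, gives $e^{i\xi_j}-1=dh_j+h_jd$. We set $k(\xi):=(e^{i\xi_j}-1)^{-1}h_j(\xi)$, where $j$ maximizes $|\xi_j|$, and extend $k$ equivariantly to all boundary planes. Then
\[
dk+kd=1\,,\qquad |k(\xi)|\lesssim|\xi|^{-1}\,.
\]

Let $\iota$ be the extension by zero of $0$-cochains on the boundary planes, and set
\[
\Psi:=(rB_0-b_\la r)Q\,,\qquad B:=B_0-d\iota k\Psi\,.
\]
We have $dBQ=Q$ and $d\Psi=(1-db_\la)rQ$. Consequently
\begin{equation}\label{seifert identities}
(rB-b_\la r)Q=kd\Psi=k(1-db_\la)rQ\,,\qquad k\Psi=k(c-1)^{-1}rhQ-kb_\la rQ\,.
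\end{equation}
Splitting $k$ at $|\xi|=\sqrt\la$ shows that $\nu(kU)\lesssim\la+\la^{-1}\norm U_2^2$ for every $U$. By \eqref{b bounds} this gives $\nu(k(1-db_\la))\lesssim\la$ and $\nu(\la kb_\la)\lesssim\la L$.

It remains to estimate $k(c-1)^{-1}$. Let $g(\xi):=|\xi|\,|e^{in\cdot\xi}-1|$ and $0<t\le1$. Each dyadic annulus with $|\xi|\ge\sqrt t$ meets $\{g\le t\}$ in a set of measure $O(t)$, and the remaining disc also has measure $O(t)$. So $\{g\le t\}$ has measure $O(t\log(2/t))$. Summing over $t=2^j\la$ yields
\[
\nu\big(\la k(c-1)^{-1}\big)\lesssim\int\min(1,\la^2g^{-2})\,d\xi\lesssim\la L\,.
\]
Together with \eqref{seifert identities} this proves the proposition.
\end{proof}

Now let $N$ be a piece that is not Seifert fibred. By Thurston's hyperbolization theorem (see \cite{Kap}) there is a geometrically finite Kleinian group $\Gamma$, with domain of discontinuity $\Omega$, such that $(\HH^3\cup\Omega)/\Gamma$ is $N$ with its boundary tori removed. We delete disjoint cusp neighbourhoods and a collar of $\Omega/\Gamma$. This identifies $\wt N$ with a submanifold $X\subset\HH^3$ on which $\Gamma$ acts cocompactly. The boundary planes of $X$ are horospheres, and they bound disjoint horoballs outside $X$.

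Each component $S$ of $\partial X$ cuts off a component $U_S$ of $\HH^3\setminus X$. If $S$ is a horosphere, let $\zeta_S$ be its point at infinity. Otherwise choose $\zeta_S\in\Omega$ such that $U_S$ contains a half-space around $\zeta_S$.

Simplices of $X$ have bounded size, and every unit ball of $\HH^3$ contains a bounded number of vertices. Let $D$ be the distance from a fixed point $o\in X$. Comparing sums over vertices with volumes gives
\begin{equation}\label{count}
\sum_{p:\,D(p)\le R}e^{-2D(p)}\lesssim R\,,\qquad R\ge1\,.
\end{equation}
If $N$ has infinite volume, then the critical exponent of $\Gamma$ is less than $2$ by \cite{Su,Tu}. In that case
\begin{equation}\label{count infinite}
\sum_pe^{-(2-\eps)D(p)}<\infty\qquad\text{for some }\eps>0\,.
\end{equation}
We set $w:=1/\la$ if $N$ has finite volume, and $w:=1$ otherwise.

\begin{proposition}[Hyperbolic pieces]\label{prop:hyperbolic}
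The piece $N$ has primitives of cost $\la^2L^2w$. If $\partial N$ contains no torus, then there is a bounded operator $B$ with $dBQ=Q$.
\end{proposition}

The proof uses two lemmas. For the first, the \emph{flux} of a finitely supported $2$-cochain through an oriented surface is its sum over the triangles of that surface.

\begin{lemma}[Fluxes]\label{lem:flux}
Let $Y$ be reduced with non-empty boundary. A finitely supported $2$-cocycle on $\wt Y$ is the coboundary of a finitely supported cochain if and only if its fluxes through all components of $\partial\wt Y$ vanish. The families of fluxes that occur are exactly the finitely supported families with sum zero.
\end{lemma}

This is Poincar\'e duality; see Appendix~\ref{app:top}. The second lemma corrects boundary values.

\begin{lemma}[Potentials on planes]\label{lem:potential}
Let $x$ be a Euclidean coordinate on a plane, centred at any point. Let $\eta$ be a closed $1$-cochain on the plane with $|\eta|\le s(1+|x|)^{-2}$. Then there is a finitely supported $0$-cochain $\varphi$ such that
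\[
\norm\varphi^2\lesssim s^2L\,,\qquad \norm{\eta-d\varphi}^2\lesssim s^2\la^2\,.
\]
The constants do not depend on the plane, the centre or $s$.
\end{lemma}

\begin{proof}
Write $\eta=d\varphi_0$. For large $t$, any two vertices in $\{t\le|x|\le2t\}$ are joined by $O(t)$ edges in $\{|x|\ge t/2\}$. So $\varphi_0$ oscillates by $O(s/t)$ on this annulus. It follows that $\varphi_0$ has a limit at infinity, which we take to be zero, and then $|\varphi_0|\lesssim s(1+|x|)^{-1}$. Put $\varphi:=\chi_0(\la|x|)\varphi_0$. The cochain $\eta-d\varphi$ is supported in $\{|x|\gtrsim1/\la\}$ and has size $O(s|x|^{-2})$. Both bounds follow by summation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyperbolic}]
The first step reduces the claim to the construction of a single cochain. Steps~2 to~5 carry out that construction, and Step~6 treats the case without tori. We use upper half-space coordinates $(x,y)\in\R^2\times(0,\infty)$. On a plane $\{y=1\}$ the horospherical metric and the chosen flat metric are uniformly comparable.

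\medskip\noindent Step 1: We claim that for each fixed, finitely supported $2$-cocycle $\om$ on $X$ there is $a\in C^1(N)$ with
\begin{equation}\label{single}
\la^2\norm a^2+\norm{da-\om}^2+\norm{ra-b_\la r\om}^2\lesssim\la^2L^2w\,.
\end{equation}
To see that this suffices, note that $N$ is homotopy equivalent to a finite $2$-complex. Hence there are cochain maps $f,g$ through the cochains of that complex, and a homotopy $1-gf=dh+hd$, all given by matrices over $\Z\Gamma$. On $C^2(N)$ set $\Pi:=gf+dh=1-hd$. The first expression shows $d\Pi=0$, and the second shows $\Pi Q=Q$. For one triangle $\sigma$ in each orbit, let $B\delta_\sigma$ be the cochain from \eqref{single} for $\om=\Pi\delta_\sigma$. Then
\[
\norm{\la B}_2^2+\norm{dB-\Pi}_2^2+\norm{rB-b_\la r\Pi}_2^2\lesssim\la^2L^2w\,,
\]
and multiplication by $Q$ gives the bound in Definition~\ref{def:cost}.

By linearity and Lemma~\ref{lem:flux}, it is enough to prove \eqref{single} in two cases. The first is $\om=d\delta_e$ for an edge $e$. The second is one cocycle with fluxes $\pm1$ through two given components $S,S'$ of $\partial X$ and no other flux. We treat the second case and return to the first at the end of Step~5.

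\medskip\noindent Step 2: We construct this cocycle together with an exact primitive. Let $(\rho,u,\theta)$ be Fermi coordinates around the geodesic from $\zeta_{S'}$ to $\zeta_S$, which we call the axis. The metric is
\[
d\rho^2+\cosh^2\!\rho\,du^2+\sinh^2\!\rho\,d\theta^2\,,
\]
and $u\to+\infty$ towards $\zeta_S$. If $S$ is a plane, we centre its coordinate at its intersection with the axis. Then $\theta$ is the polar angle of the horospherical metric on $S$. The chosen flat metric has the same affine structure, so its polar angle is $\theta+\psi_+(\theta)$ with $\psi_+$ smooth and periodic. If $S$ is not a plane we put $\psi_+:=0$. We define $\psi_-$ from $S'$ in the same way, and set
\[
\Theta:=\frac{\kappa(\rho)}{2\pi}\,d\Big(\theta+\kappa(u)\psi_+(\theta)+\kappa(-u)\psi_-(\theta)\Big)\,,\qquad
\beta(e):=\int_e\Theta\,,\qquad \om:=d\beta\,.
\]
The form of the metric shows that $|\beta|\lesssim e^{-\rho}$.

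The form $d\Theta$ is a Thom form of the axis, supported in the tube $\{\rho\le1\}$. The ends of the tube lie in $U_S$ and $U_{S'}$, so the tube meets $X$ in a compact set. Hence $\om$ is finitely supported. Its fluxes are the intersection numbers of the axis with the components of $\partial X$. These are $\pm1$ for $S$ and $S'$, and zero otherwise.

\medskip\noindent Step 3: On each boundary plane $H$ the cochain $\eta_H:=(r\beta-b_0r\om)|_H$ is closed. We show that
\begin{equation}\label{eta decay}
|\eta_H|\lesssim s_H(1+|x|)^{-2}\,,\qquad s_H:=\max_He^{-\rho}\,,
\end{equation}
uniformly in $H$, for a suitably centred coordinate $x$. Call $H$ \emph{exceptional} if it meets the tube. There are finitely many exceptional planes.

Suppose that $H\ne S,S'$. Choose coordinates in which $H=\{y=1\}$ and the axis is a semicircle of radius $s$ about $x=0$. The distance to the axis is at least the distance to the hemisphere containing it, so
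\[
\sinh\rho(x,1)\ge\frac{1+|x|^2-s^2}{2s}\,.
\]
If $H$ is not exceptional, then $s=s_H\le e^{-1}$ and $\om|_H=0$, which gives \eqref{eta decay}. If $H$ is exceptional, then the same inequality gives $|\beta|\lesssim|x|^{-2}$ for large $|x|$, and we use \eqref{b far} with $q=0$.

Finally let $H$ be $S$ or $S'$. By construction $\Theta|_H=q\vartheta$ for large $|x|$, with $q=\pm1$. By Stokes' theorem $q$ is the total sum of $\om|_H$. So \eqref{eta decay} again follows from \eqref{b far}.

\medskip\noindent Step 4: We introduce a cutoff. If $S$ is a plane, let $x_S(p)$ be the coordinate of the point of $S$ nearest to $p$, and likewise for $S'$. Set
\[
\chi:=\chi_0(\la\rho)\,\chi_0(\la|x_S|)\,\chi_0(\la|x_{S'}|)\,,
\]
where a factor is omitted if the corresponding component is not a plane. This function changes by $O(\la)$ along edges of $X$, and it equals $1$ near the support of $\om$. Let $\mathcal H$ be the set of boundary planes having a vertex where $\chi\ne0$. Let $V$ be the set of vertices with $\rho\le3/\la$ and $|u|\le2L$. We claim that
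\begin{equation}\label{mass}
\norm\beta_\chi^2+\sum_{H\in\mathcal H}s_H^2\lesssim1+\sum_{p\in V}e^{-2\rho(p)}\lesssim Lw\,.
\end{equation}

If $S$ is not a plane, then $u$ is bounded above on $X$. If $S$ is a plane, choose coordinates with $S=\{y=1\}$ and the axis equal to $\{x=0\}$. Then
\begin{equation}\label{cusp coordinates}
X\subset\{y\le1\}\,,\qquad u=\log|(x,y)|+\mathrm{const}\,,\qquad \cosh\rho=|(x,y)|/y\,,
\end{equation}
and every other boundary horosphere has Euclidean diameter at most one. Hence $u\le L+O(1)$ near the support of $\chi$ and on every $H\in\mathcal H$ other than $S$. The same applies to $-u$ and $S'$. So $V$ contains all vertices near the support of $\chi$. It also contains a vertex with $e^{-\rho}\sim s_H$ on each non-exceptional $H\in\mathcal H$. This proves the first inequality in \eqref{mass}.

For the second it suffices to show that each slab $\{j\le u\le j+1\}$ contributes $O(w)$. Since the volume form is $\sinh\rho\cosh\rho\,d\rho\,du\,d\theta$, a slab always contributes $O(1/\la)$. Now let $N$ have infinite volume. For $j$ in a bounded range we have $e^{-\rho}\lesssim e^{-D}$, and \eqref{count infinite} applies. For large positive $j$ the slab misses $X$ unless $S$ is a plane. In that case \eqref{cusp coordinates} gives $e^{-\rho}\lesssim ye^{-j}$ and $|x|\lesssim e^j$. The slab is then covered by $O(e^{2j})$ translates, under the stabilizer of $S$, of a fixed vertical column. In that column $y\sim e^{-D}$ on $X$, so $\sum y(p)^2<\infty$ by \eqref{count infinite}. The slab therefore contributes $O(1)$. Negative $j$ are treated with $S'$.

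\medskip\noindent Step 5: For $H\in\mathcal H$ let $\varphi_H$ be the potential of $\eta_H$ from Lemma~\ref{lem:potential}, extended by zero to $X$. Set
\[
\varphi:=\sum_{H\in\mathcal H}\varphi_H\,,\qquad a:=\chi\,(\beta-d\varphi)\,.
\]
The planes are disjoint, so \eqref{mass} gives $\norm{\beta-d\varphi}_\chi^2\lesssim L^2w$. By \eqref{leibniz} the first two terms of \eqref{single} obey the required bound. The third term vanishes on planes outside $\mathcal H$. On $H\in\mathcal H$ we have
\[
ra-b_\la r\om=\chi\,(\eta_H-d\varphi_H)+(\chi\,b_0r\om-b_\la r\om)\,.
\]
By Lemma~\ref{lem:potential} and \eqref{mass}, the first summands have total squared norm $O(\la^2Lw)$.

The second summand vanishes unless $H$ is exceptional. On an exceptional plane we have $\rho\lesssim L$ wherever $|x|\lesssim1/\la$. Moreover, $x_S$ is bounded on $H$ if $H\ne S$, and likewise for $S'$. Thus $\chi=\chi_0(\la|x|)$ on $H$ if $H$ is $S$ or $S'$, and otherwise $\chi=1$ on $\{|x|\le1/\la\}$. In both cases the second summand vanishes for $|x|\le1/(2\la)$, and by \eqref{b far} it is $O(|x|^{-2})$ elsewhere. Its squared norm is $O(\la^2)$. This proves \eqref{single} in the second case.

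For $\om=d\delta_e$ we take $\beta:=\delta_e$ and $\chi:=1$. If $e$ lies in no plane, then $a:=\beta$ satisfies \eqref{single}. If $e$ lies in a plane $H$, then $\om|_H$ has total sum zero, so $|\eta_H|\lesssim(1+|x|)^{-2}$ by \eqref{b far}. The estimates just given apply to $a:=\beta-d\varphi_H$.

\medskip\noindent Step 6: Suppose that $\partial N$ contains no torus. Then $u$ is bounded on $X$ in Step~2, so $|\beta|\lesssim e^{-D}$. Hence every finitely supported cocycle has an exact primitive of size $O(e^{-D})$. Step~1 gives an operator $B$ with $dBQ=Q$, whose matrix entries are convolutions with functions $v$ on $\Gamma$ that satisfy $|v(\gamma)|\lesssim e^{-D(\gamma o)}$.

The group $\Gamma$ is now convex cocompact. So it is word hyperbolic, and its word length satisfies $|\gamma|\lesssim1+D(\gamma o)$. Word hyperbolic groups have the rapid decay property \cite{Jo,dlH}: for some $m$, convolution with $v$ has operator norm at most $C\norm{(1+|\gamma|)^mv}_{\ell^2}$. This is finite by \eqref{count infinite}, so $B$ is bounded.
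\end{proof}

\section{Almost closed cochains}\label{sec:lower}

Propositions~\ref{prop:gluing}, \ref{prop:seifert} and~\ref{prop:hyperbolic} show that every $M$ in Theorem~\ref{thm:main} satisfies
\begin{equation}\label{upper}
F_M(\la)\lesssim\la L^2\,.
\end{equation}
A lower bound requires cochains that have small coboundary but are far from all cocycles. We construct them inside one critical piece, and certify their distance from the cocycles by pairing them with a cycle. We call $z\in C^1(N)$ \emph{bounded} if $\delta_\gamma\mapsto\gamma z$ extends to a bounded operator on $\ell^2(\pi_1N)$.

\begin{lemma}[Test cochains]\label{lem:test}
Let $N$ be a critical piece. There is a bounded $z\in C^1(N)$ with $d^*z=0$, and for each small $\la$ there is $a_\la\in C^1(N)$, such that
\[
ra_\la=0\,,\qquad |\langle a_\la,z\rangle|\ge\tfrac12\,,\qquad \la^2\norm{a_\la}^2+\norm{da_\la}^2\lesssim\la L\,.
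\]
\end{lemma}

\begin{proof}
We construct $z$ for both kinds of critical pieces at once, and then $a_\la$ for each kind.

\medskip\noindent Step 1: Put $X:=\wt N$. If $N$ is hyperbolic, let $\pi:X\to\HH^3$ be the inclusion and $\Gamma:=\pi_1N$. If $N$ is Seifert fibred, it has a finite cover $\Sigma\times S^1$, where $\Sigma$ is a finite area hyperbolic surface with its cusps truncated along horocycles. Then $X=\wt\Sigma\times\R$. In this case let $\pi:X\to\HH^2$ and $t:X\to\R$ be the projections, and $\Gamma:=\pi_1\Sigma$. In both cases $D(p)$ denotes the distance of $\pi(p)$ from a fixed point $o\in\pi(X)$.

The group $\Gamma$ contains a Schottky subgroup of rank two. We map its four-valent Cayley tree equivariantly to the $1$-skeleton of $X$. The composition with $\pi$ is a quasi-isometric embedding, so it extends continuously and injectively to the ends of the tree. Consider the flow on the tree that has value $1$ on a fixed oriented edge and splits equally at all further vertices on both sides. It has value $3^{-n}$ on the $2\cdot3^n$ edges at distance $n\ge1$ from that edge. Let $z$ be its image in $X$. Then $d^*z=0$.

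Haagerup's inequality \cite{Ha} states that convolution with a function supported on words of length $n$ in a free group has norm at most $n+1$ times its $\ell^2$-norm. Since $\sum(n+1)3^{-n/2}<\infty$, the cycle $z$ is bounded.

The ends ahead of the fixed edge and those behind it form two disjoint compact sets at infinity. Choose a smooth function on the closed Poincar\'e ball or disc that equals $1$ near the first set and $0$ near the second. Let $f$ be its pullback to the vertices of $X$. Then
\begin{equation}\label{df}
|df|\lesssim e^{-D}\,,\qquad \sum_edf(e)\,z(e)=1\,,
\end{equation}
and the sum has only finitely many non-zero terms.

For a boundary plane $H$ choose coordinates with $\pi(H)=\{y=1\}$ and $o=(0,s_H)$, where $s_H\le1$. On $H$ we have $\cosh D=(1+|x|^2+s_H^2)/(2s_H)$. Therefore $s_H=\max_He^{-D}$ and
\begin{equation}\label{df decay}
e^{-D}\lesssim s_H(1+|x|)^{-2}\qquad\text{on }H\,.
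\end{equation}

\medskip\noindent Step 2: Let $N$ be hyperbolic and put $\chi:=\chi_0(\la D)$. On each plane where $\chi$ does not vanish identically, apply Lemma~\ref{lem:potential} to $df|_H$. Let $\varphi$ be the sum of these potentials, extended by zero. By \eqref{count} the sum of $s_H^2$ over these planes is $O(1/\la)$, so $\norm\varphi^2\lesssim L/\la$. Hence $a':=\chi(df-d\varphi)$ satisfies
\[
\norm{a'}^2\lesssim L/\la\,,\qquad \norm{da'}^2\lesssim\la L\,,\qquad \norm{ra'}^2\lesssim\la\,.
\]
Let $a_\la$ be $a'$ with its values on $\partial X$ replaced by zero. It obeys the required norm bound. By \eqref{leibniz} it differs from $\chi\,df-d(\chi\varphi)$ by a cochain of squared norm $O(\la L)$. Since $\chi\varphi$ is finitely supported and $d^*z=0$, \eqref{df} gives $\langle a_\la,z\rangle\to1$.

\medskip\noindent Step 3: Let $N$ be Seifert fibred. On each plane $H$ replace $f$ by its limit at the ideal point of the horocycle $\pi(H)$, and call the result $f'$. Integrating \eqref{df decay} along the horocycle gives $|f-f'|\lesssim s_H(1+|x|)^{-1}$ on $H$, where now $x\in\R$. Areas of discs in $\HH^2$ grow like $e^D$. So $\sum_Hs_H^2<\infty$, and the sum of $e^{-2D}$ over a slab $\{j\le t\le j+1\}$ is bounded uniformly in $j$. Thus $f-f'$ and $df'$ have uniformly bounded $\ell^2$-norms on these slabs.

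The cochain $a_\la:=\chi_0(\la|t|)\,df'$ vanishes on $\partial X$ and satisfies $\norm{a_\la}^2\lesssim1/\la$ and $\norm{da_\la}^2\lesssim\la$. The support of $z$ lies in finitely many slabs. There the cutoff equals $1$ and $f-f'$ is square summable. So $\langle a_\la,z\rangle=1$ by \eqref{df} and $d^*z=0$.
\end{proof}

\begin{proposition}[Lower bound from a critical piece]\label{prop:critical}
If $M$ has a critical piece, then $F_M(\la)\gtrsim\la L^{-4}$.
\end{proposition}

\begin{proof}
Let $N$ be critical. We extend $z$ and $a_\mu$ by zero from one copy of $\wt N$ to $\wt M$. Since $ra_\mu=0$, this does not change $\norm{da_\mu}$. By Proposition~\ref{prop:LL} we have $b_1^{(2)}(N)=0$. So $z$ is a limit of boundaries in $\wt N$, hence also in $\wt M$, and it is orthogonal to $\ker d\subset C^1(M)$.

Let $Z:\ell^2(G)\to C^1(M)$ be the bounded operator with $Z\delta_g=gz$. Every equivariant projection $P$ satisfies $\norm{Pz}^2=\tr Z^*PZ\lesssim\tr P$. The Cauchy--Schwarz inequality and the spectral theorem now give
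\[
\tfrac14\le\big(\mu^2\norm{a_\mu}^2+\norm{da_\mu}^2\big)\,\big\langle z,(\mu^2+d^*d)^{-1}z\big\rangle
\lesssim\mu\log\frac1\mu\int_{(0,\infty)}\frac{dF_M(t)}{\mu^2+t^2}\,.
\]
The range $t\le\la$ contributes at most $F_M(\la)/\mu^2$ to the integral. By \eqref{upper} and dyadic summation, the range $t>\la$ contributes $O(L^2/\la)$. Take $\mu:=\eps\la L^{-3}$ with a fixed $\eps>0$. For small $\la$ we have $\log(1/\mu)\le2L$, and we obtain
\[
1\le C\big(\eps^{-1}\la^{-1}L^4F_M(\la)+\eps\big)
\]
with $C$ independent of $\eps$. Choosing $\eps\le1/(2C)$ proves the claim.
\end{proof}

\begin{proposition}[Lower bound from a torus]\label{prop:torus}
If all pieces of $M$ have infinite volume and $\mathcal T\ne\emptyset$, then $F_M(\la)\gtrsim\la^2$.
\end{proposition}

\begin{proof}
Let $H$ be a plane, with stabilizer $A\cong\Z^2$. Every lift of a piece contains a component of $\partial\wt M$ that is not a plane. Hence either $H$ separates two components of $\partial\wt M$, or $H$ is itself one of at least two such components. Lemma~\ref{lem:flux} and Stokes' theorem provide a finitely supported $2$-cocycle $\om$ on $\wt M$ with flux $1$ through $H$.

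Let $\tau$ be the sum of one positively oriented triangle from each $A$-orbit in $H$. Define bounded operators $J,W:\ell^2(G)\to C^2(M)$ by $J\delta_g:=g\tau$ and $W\delta_g:=g\om$. Let $p$ be the projection on $\ell^2(G)$ induced from the Fourier multiplier $\mathbf 1(|\xi|\le\la)$ on $\ell^2(A)$. Then $\tr p\sim\la^2$. The chain $\tau$ projects to a cycle in $H/A$, so the symbol of $d^*J$ vanishes at $\xi=0$. Thus $\norm{d^*Jp}\lesssim\la$.

For fixed $g\in A$ we have $(p\delta_1)(g)=(1+O(\la))\tr p$. The sum $\sum_{g\in A}\langle g\tau,\om\rangle$ is finite and equals the flux. Therefore
\[
\tr W^*Jp=\langle Jp\delta_1,\om\rangle=(1+O(\la))\tr p\,.
\]
For $K\ge1$ let $P$ and $P'$ be the spectral projections of $|d^*|$ on $C^2(M)$ for $(0,K\la]$ and $(K\la,\infty)$. Since $b_2^{(2)}(M)=0$, the range of $W$ is orthogonal to $\ker d^*$, so $W^*=W^*(P+P')$. Moreover, $\norm{P'Jp}\le\norm{d^*Jp}/(K\la)\lesssim1/K$. We conclude that
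\[
\tr p\lesssim|\tr W^*PJp|+|\tr W^*P'Jp|\lesssim F_M(K\la)+K^{-1}\tr p\,,
\]
with constants independent of $K$. A large fixed $K$ gives the claim.
\end{proof}

\section{Sol and graph manifolds}\label{sec:forms}

In the two propositions of this section $M$ is closed, and we work with square integrable forms on $\wt M$. Suppose that $\mathcal V$ is a closed $G$-invariant space of one-forms in the domain of $d$, and that
\begin{equation}\label{variational}
\norm{da}<\la\dist(a,\ker d)\qquad\text{for all }0\ne a\in\mathcal V\,.
\end{equation}
Then $\mathbf 1_{(0,\la]}(|d|)$ is injective on $\mathcal V$. By the comparison of Riemannian and simplicial spectral density functions \cite[Theorem~2.68]{Lu}, it follows that $F_M(C\la)\ge\dim_G\mathcal V$ for small $\la$.

\begin{proposition}[Sol manifolds]\label{prop:sol}
A closed Sol manifold satisfies $F_M(\la)\gtrsim\la/L$.
\end{proposition}

\begin{proof}
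We equip $\R^3$ with the metric $e^{2t}dx^2+e^{-2t}dy^2+dt^2$. After passing to a finite cover, $G$ lies in the group Sol generated by the translations in $(x,y)$ and the maps $(x,y,t)\mapsto(e^{-v}x,e^vy,t+v)$.

Let $s>0$ be small, and consider frequencies $\xi,\eta>0$ with $s/2\le\xi\eta\le s$. Set $t_-:=\log\xi$ and $t_+:=-\log\eta$, so that $\ell:=t_+-t_-\sim\log(1/s)$. With
\[
p(t):=\kappa(t-t_-+1)\,,\qquad q(t):=\kappa(t_+-t+1)\,,\qquad E:=e^{i(\xi x+\eta y)}\,,
\]
we define $a_{\xi\eta}:=E\,(i\xi pq\,dx+p'\,dt)$. Since $q=1$ on the support of $p'$,
\[
da_{\xi\eta}=E\,\big(\xi\eta\,pq\,dx\wedge dy+i\xi pq'\,dt\wedge dx+i\eta p'\,dy\wedge dt\big)\,.
\]
We have $|\xi\,dx|=e^{t_--t}$ and $|\eta\,dy|=e^{t-t_+}$. Taking $L^2$-norms in the variable $t$ alone, we find $\norm{a_{\xi\eta}}\sim1$ and $\norm{da_{\xi\eta}}^2\lesssim s^2\ell$.

A closed one-form with frequency $(\xi,\eta)$ equals $d(E\psi)$ for a function $\psi(t)$, and
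\[
\norm{a_{\xi\eta}-d(E\psi)}^2\ge\int_{t_-}^{t_+}\Big(e^{2(t_--t)}|1-\psi|^2+e^{2(t-t_+)}|\psi|^2+|\psi'|^2\Big)\,dt\gtrsim\frac1\ell\,.
\]
Indeed, if the integral is below a small constant, then $|1-\psi|<\frac13$ somewhere in $[t_-,t_-+1]$ and $|\psi|<\frac13$ somewhere in $[t_+-1,t_+]$. This forces $\int|\psi'|^2\ge1/(9\ell)$.

Let $\mathcal V$ consist of the superpositions of the forms $a_{\xi\eta}$ with square integrable coefficients. This space is closed. It is invariant under Sol, because the maps above pull $a_{\xi\eta}$ back to $a_{e^{-v}\xi,\,e^v\eta}$. By Plancherel's theorem it satisfies \eqref{variational} with $\la=Cs\log(1/s)$. The projection onto $\mathcal V$ has trace density
\[
\frac1{4\pi^2}\iint\frac{|a_{\xi\eta}(t)|^2}{\norm{a_{\xi\eta}}^2}\,d\xi\,d\eta=\frac s{8\pi^2}\,.
\]
Here we used that $d\xi\,d\eta=d(\xi\eta)\,dt_-$, and that $|a_{\xi\eta}(t)|$ depends only on $\xi\eta$ and $t-t_-$. Thus $F_M(C's\log(1/s))\gtrsim s$, which is the claim.
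\end{proof}

In a graph manifold the two fibre directions at a JSJ torus produce singular values of size $|\xi_1\xi_2|$. This is the origin of the logarithm in Theorem~\ref{thm:graph}.

\begin{proposition}[Graph manifolds]\label{prop:graph}
Under the assumptions of Theorem~\ref{thm:graph} we have $F_M(\la)\gtrsim\la L$.
\end{proposition}

\begin{proof}
After passing to a finite cover, every piece is a product $\Sigma\times S^1$ with $\chi(\Sigma)<0$ \cite[Lemma~2.1]{KL}. The two fibres at each JSJ torus are not parallel, and we may take the gluing maps to be affine. We use product metrics on the pieces, which changes $L^2$-norms only by constant factors.

Since $\pi_1\Sigma$ is non-amenable, the Neumann Laplacian on $\wt\Sigma$ is invertible (cf.\ \cite{Br}). Together with the trace theorem this gives
\begin{equation}\label{poincare}
\norm v_{L^2(\partial X)}\lesssim\norm{dv}_{L^2(X)}\,,\qquad v\in H^1(X)\,,\quad X=\wt\Sigma\times\R\,.
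\end{equation}
It also gives an $L^2$-bounded equivariant operator $\mathcal E$ that extends a one-form $g\,dx$ on $\partial\wt\Sigma$ to a closed one-form on $\wt\Sigma$. Namely, let $\zeta$ be a collar cutoff equal to $1$ near the boundary. Solve the Neumann problem $d{*dv}=d\zeta\wedge g\,dx$, and put $\mathcal E(g\,dx):=\zeta g\,dx-{*dv}$. The Neumann condition says that $*dv$ has no tangential component on the boundary. On $X$ we apply $\mathcal E$ for each value of the fibre coordinate $t$, so that
\begin{equation}\label{extension}
d\,\mathcal E(g\,dx)=dt\wedge\mathcal E(\partial_tg\,dx)\,.
\end{equation}

Fix a JSJ torus $T$ and number its sides $1$ and $2$. On the planes over $T$ choose affine coordinates $(x_1,x_2)$, equivariant up to translations, such that the fibres of side $j$ are parallel to the $x_j$-axis. Let $\mathcal U$ be the space of square integrable functions $\psi$ on the union of these planes whose Fourier transform on each plane is supported in
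\[
\{\xi\in\R^2:\ |\xi|\le\eps\,,\ |\xi_1\xi_2|\le\la\}\,.
\]
The dimension $\dim_G\mathcal U$ is proportional to the area of this set. For fixed $\eps>0$ it therefore has order $\la L$.

For $\psi\in\mathcal U$, let $\zeta\psi$ be the extension of $\psi$ into the collars on side $1$, taken to be zero elsewhere. On each lift $X$ of a piece we define
\[
a_\psi:=d(\zeta\psi)-\mathcal E_1(\partial_2\psi\,dx_2)+\mathcal E_2(\partial_1\psi\,dx_1)\,.
\]
Here $\mathcal E_j$ extends the data on those planes over $T$ of which $X$ is side $j$, with zero data on all other boundary planes. This makes sense because $dx_2$ vanishes on the fibres of side $1$, and $dx_1$ on those of side $2$.

The form $a_\psi$ is smooth on each $X$. Its tangential part equals $\partial_1\psi\,dx_1$ from both sides of a plane over $T$, and it vanishes on all other planes. So $a_\psi$ lies in the domain of $d$ on $\wt M$. By \eqref{extension},
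\[
\norm{a_\psi}\lesssim\norm\psi\,,\qquad \norm{da_\psi}\lesssim\norm{\partial_1\partial_2\psi}\le\la\norm\psi\,.
\]

Since $b_1^{(2)}(M)=0$, the forms $dv$ with $v\in C_c^\infty(\wt M)$ are dense in $\ker d$. The function $\zeta\psi-v$ jumps by $\psi$ across the planes over $T$. We apply \eqref{poincare} to it on every $X$ and sum the squares. This gives
\[
\norm\psi\lesssim\norm{a_\psi-dv}+\norm{\nabla\psi}\lesssim\norm{a_\psi-dv}+\eps\norm\psi\,,
\]
with constants independent of $\eps$. For small $\eps$ we conclude that $\dist(a_\psi,\ker d)\gtrsim\norm\psi$. Thus $\mathcal V:=\{a_\psi:\psi\in\mathcal U\}$ is closed, has the same dimension as $\mathcal U$, and satisfies \eqref{variational} with $C\la$ in place of $\la$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A closed manifold with only flat pieces is a torus bundle or a union of two twisted $I$-bundles. It is therefore a Seifert or a Sol manifold. Since the group of a critical piece contains $\Z^2$, the three cases are exhaustive and mutually exclusive.

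In case (i) the upper bound is \eqref{upper}. The lower bound is Proposition~\ref{prop:critical} or Proposition~\ref{prop:sol}.

In case (ii), suppose first that all pieces are flat. Then $M$ is finitely covered by $T^2\times I$, and $F_M(\la)\sim\la^2$ by the Fourier transform. Otherwise, minimality of the JSJ decomposition implies that every flat piece is a twisted $I$-bundle attached to a piece of infinite volume. If there are such pieces, we pass to the double cover defined by the intersection number mod $2$ with their core Klein bottles. Each twisted $I$-bundle lifts to $T^2\times I$, which we absorb into a neighbouring piece, and every other piece lifts to two copies of itself. So we may assume that all pieces have infinite volume. Then $\mathcal T\ne\emptyset$, because a convex cocompact group does not contain $\Z^2$. The upper bound follows from Propositions~\ref{prop:gluing} and~\ref{prop:hyperbolic} with $w=1$. The lower bound is Proposition~\ref{prop:torus}.

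In case (iii) we have $\mathcal T=\emptyset$, so $M$ is a single piece of infinite volume without boundary tori. The second parts of Proposition~\ref{prop:hyperbolic} and Lemma~\ref{lem:parametrix} show that $F_M$ vanishes near zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The upper bound follows from Propositions~\ref{prop:gluing} and~\ref{prop:seifert}. The lower bound is Proposition~\ref{prop:graph}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The list of values of $\alpha_2$ follows from Lemma~\ref{lem:reduction}, Proposition~\ref{prop:LL} and Theorem~\ref{thm:main}. The invariant $\alpha_1$ is the growth degree of $G$ if $G$ is infinite and virtually nilpotent, and it is $\infty$ or $\infty^+$ otherwise \cite[Theorem~2.55]{Lu}. For closed $M$, Poincar\'e duality on an orientable cover gives $\alpha_3=\alpha_1$. If $\partial M\ne\emptyset$, then $M$ is homotopy equivalent to a $2$-complex and $\alpha_3=\infty^+$.

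A non-trivial knot exterior is reduced, is not flat and has no piece of infinite volume. Hence it has a critical piece. An orientable closed aspherical manifold is reduced, and by Proposition~\ref{prop:LL} and Theorem~\ref{thm:main} it has $\alpha_2=1$ unless it is modelled on $\R^3$ or Nil. The non-orientable case follows by passing to a double cover.
\end{proof}

\appendix

\section{Example}

A small example shows why gluing does not lower the exponent. The exterior of an open chain of four circles in $S^3$ has two Seifert pieces, and its group is
\[
G=\langle a,b,c,e\mid[a,b],\ [b,c],\ [c,e]\rangle\,.
\]
The fibres are $b$ and $c$. In the presentation complex the boundary of a $2$-chain $(x,y,z)\in\ell^2(G)^3$ has components
\[
u_a=(1-b)x\,,\quad u_b=(a-1)x+(1-c)y\,,\quad u_c=(b-1)y+(1-e)z\,,\quad u_e=(c-1)z\,.
\]
Since $b$ commutes with $a$, we recover the chain as
\[
x=(1-b)^{-1}u_a\,,\qquad z=(c-1)^{-1}u_e\,,\qquad y=(1-c)^{-1}u_b+(1-c)^{-1}(1-b)^{-1}(1-a)u_a\,.
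\]
Each of $1-b$ and $1-c$ has spectral density of order $\la$. A product of two such operators can have density of order $\la^{1/2}$, as $(1-b)^2$ does, and adding reciprocal exponents gives only this bound. Here, however, $b$ and $c$ are independent coordinates on the dual of the JSJ torus group. The set $\{|1-b|\,|1-c|\le\la\}$ has measure of order $\la L$, in agreement with Proposition~\ref{prop:seifert}.

\section{Topological facts}\label{app:top}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Definition \eqref{def F} applies to every finite connected complex and involves only its $2$-skeleton. Two finite $2$-complexes with the same fundamental group become homotopy equivalent after wedging with $2$-spheres, and these spheres do not change the non-zero spectrum of $|d|$. Hence $\alpha_2$ depends only on the fundamental group, and it is unchanged under passage to subgroups of finite index.

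For a wedge of complexes, $d:C^1\to C^2$ is the direct sum of the operators induced from the summands. So the spectral density functions add, and $\alpha_2$ of a free product is the minimum over its free factors. The group of the orientable cover of $M$ is the free product of the groups of the factors, a free group and finitely many finite groups. Free groups and finite groups have $\alpha_2=\infty^+$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
Finitely supported cochains on $X:=\wt Y$ compute cohomology with compact supports. Poincar\'e duality gives $H_c^2(X)\cong H_1(X,\partial X)$ and $H_c^2(\partial X)\cong H_0(\partial X)$, and the second isomorphism records the fluxes. Up to sign, restriction to $\partial X$ corresponds to the connecting map $H_1(X,\partial X)\to H_0(\partial X)$. Since $X$ is connected and simply connected, this map is injective, and its image consists of the elements with sum zero.
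\end{proof}

\begin{thebibliography}{99}
\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.
\bibitem{Bo} M.~Bourdon, \emph{Cohomologie et actions isom\'etriques propres sur les espaces $L_p$}, in: Geometry, topology, and dynamics in negative curvature, Cambridge University Press, 2016.
\bibitem{Br} R.~Brooks, \emph{The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. \textbf{56} (1981), 581--598.
\bibitem{Ef} A.~V.~Efremov, \emph{Cell decompositions and the Novikov--Shubin invariants}, Russian Math. Surveys \textbf{46} (1991), 219--220.
\bibitem{FK} T.~Fack and H.~Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.
\bibitem{Gr} \L.~Grabowski, \emph{Group ring elements with large spectral density}, Math. Ann. \textbf{363} (2015), 637--656.
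\bibitem{GS} M.~Gromov and M.~A.~Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. \textbf{1} (1991), 375--404.
\bibitem{Ha} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.
\bibitem{dlH} P.~de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I \textbf{307} (1988), 771--774.
\bibitem{JL} S.~Jitomirskaya and Y.~Last, \emph{Power-law subordinacy and singular spectra I. Half-line operators}, Acta Math. \textbf{183} (1999), 171--189.
\bibitem{Jo} P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.
\bibitem{Kam} H.~Kammeyer, \emph{$L^2$-invariants of nonuniform lattices in semisimple Lie groups}, Algebr. Geom. Topol. \textbf{14} (2014), 2475--2509.
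\bibitem{Kap} M.~Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.
\bibitem{KL} M.~Kapovich and B.~Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. \textbf{8} (1998), 841--852.
\bibitem{Lo} J.~Lott, \emph{Heat kernels on covering spaces and topological invariants}, J. Differential Geom. \textbf{35} (1992), 471--510.
\bibitem{LL} J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of 3-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.
\bibitem{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem{NS} S.~P.~Novikov and M.~A.~Shubin, \emph{Morse inequalities and von Neumann $\mathrm{II}_1$-factors}, Dokl. Akad. Nauk SSSR \textbf{289} (1986), 289--292.
\bibitem{Ol} M.~Olbrich, \emph{$L^2$-invariants of locally symmetric spaces}, Doc. Math. \textbf{7} (2002), 219--237.
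\bibitem{Pa} P.~Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. \textbf{83} (2008), 327--357.
\bibitem{Sa} R.~Sauer, \emph{Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, in: High-dimensional manifold topology, World Scientific, 2003.
\bibitem{Su} D.~Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. \textbf{153} (1984), 259--277.
\bibitem{Tu} P.~Tukia, \emph{The Hausdorff dimension of the limit set of a geometrically finite Kleinian group}, Acta Math. \textbf{152} (1984), 127--140.
\end{thebibliography}

\end{document}
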